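\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cy}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\T}{{\cal T}}
\newcommand{\Hy}{{\cal H}}
\newcommand{\lm}{{\lhd}}
\newcommand{\rmk}{{\rhd}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bt}{\boldsymbol{\tau}}

\begin{document}

\title{Space functions of simple groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a finitely generated group whose word problem is decidable by a deterministic machine of space complexity $f(n)$ is an undistorted subgroup of a finitely presented \emph{simple} group whose space function and filling length function are both equivalent to $f(n)$. Conversely, the word problem of any finitely presented group is recognized deterministically in space proportional to its space function. Nothing is lost in either direction. For example, a finitely generated group has word problem of linear space complexity if and only if it embeds in a finitely presented simple group with linear filling length.
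\end{abstract}

\section{Introduction}

The memory needed by the word problem of a group can be measured in two ways: by the tape of a Turing machine, or by the lengths of the words met when a relation is deduced from the defining relations. We show that the two measurements agree exactly once the group may be enlarged, and that the larger group can be taken simple.

Let $G=\langle A\mid{\cal R}\rangle$ be a finite presentation. A word vanishes in $G$ iff it can be taken to the empty word by inserting and deleting subwords $aa^{-1}$ ($a\in A^{\pm1}$) and $r^{\pm1}$ ($r\in\cal R$). Gromov's \emph{filling length} $FL_G(n)$ \cite{Gr} is the least $N$ such that, for every vanishing word of length $\le n$, this can be done through words of length $\le N$. The \emph{space function} $S_G(n)$ of \cite{O1}, which is the fragmenting free filling length of Bridson and Riley \cite{BR}, is defined in the same way with more freedom. One works with a finite sequence of words and measures the sum of their lengths. One may also shift a word cyclically, split a word $uv$ into $u$ and $v$, or discard an empty word. Thus $S_G\le FL_G$, and the gap can be exponential \cite{BR}.

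We write $f\preceq g$ if $f(n)\le cg(cn)+cn$ for some $c$ and all $n\ge1$, and $f\sim g$ if $f\preceq g\preceq f$. Up to $\sim$, the functions $S_G$ and $FL_G$ do not depend on the finite presentation.

The time complexity of word problems was related to Dehn functions of finitely presented overgroups in \cite{BORS}. For space, Olshanskii \cite[Theorem 1.1]{O1} proved the following. If a deterministic Turing machine ($DTM$) of space complexity $f$ decides the word problem of a finitely generated group $H$, then $H$ embeds in a finitely presented group $G$ with $S_G\sim f$. In the opposite direction \cite{O1} gives a nondeterministic machine, and hence only the deterministic bound $S_G^2$. The embedding statement for $FL$ was conjectured by Birget \cite{Bir}, and its semigroup analogue is proved in \cite{O2}. In another line of work, the conjecture of Boone and Higman \cite{BH} was recently proved by OpenAI \cite{OA1}: every finitely generated group with decidable word problem embeds in a finitely presented simple group, which can even be of type $F_\infty$ \cite{OA2}. These two statements put no bound on the filling functions of the simple group. Our main theorem gives the best possible bound for space.

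\begin{theorem}\label{main}
Let $f$ be a recursive function which is the space complexity of some $DTM$. The following are equivalent for a finitely generated group $H$.
\begin{itemize}
\item[(a)] The word problem of $H$ is recognized by a $DTM$ with space complexity $\preceq f$.
\item[(b)] $H$ is a subgroup of a finitely presented group with space function $\preceq f$.
\item[(c)] $H$ is an undistorted subgroup of a finitely presented simple group $G$ with $S_G\sim FL_G\sim f$.
\end{itemize}
\end{theorem}

One may take for $f$ the space complexity of any $DTM$ deciding the word problem of $H$. No superadditivity or lower bound on $f$ is assumed. Recursiveness cannot be dropped, since finitely presented simple groups have decidable word problem. The implication (b)$\Rightarrow$(a) comes from the next theorem, which removes the nondeterminism from \cite{O1} at no cost.

\begin{theorem}\label{converse}
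The word problem of every finitely presented group $G$ is recognized by a $DTM$ with space complexity $\preceq S_G$.
\end{theorem}

With $FL_G$ in place of $S_G$ this follows at once from Reingold's theorem on undirected connectivity \cite{Re}. The difficulty with $S_G$ is that splitting a word is not a reversible move.

\begin{cy}\label{linear}
A finitely generated group has word problem of linear (respectively, polynomial) deterministic space complexity iff it embeds in a finitely presented simple group with linear (respectively, polynomial) filling length.
\end{cy}

The linear case includes all finitely generated linear groups in characteristic zero \cite{LZ}. We also see that simplicity places no restriction on filling length other than recursiveness.

\begin{cy}\label{realiz}
(1) Every finitely presented group $\Gamma$ with decidable word problem embeds in a finitely presented simple group $G$ with $FL_G\preceq S_\Gamma$.

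(2) Up to equivalence, the following three classes coincide: filling length functions of finitely presented simple groups, recursive filling length functions of finitely presented groups, and recursive space complexities of $DTM$s.
\end{cy}

\begin{cy}\label{complete}
There is a finitely presented simple group with linear filling length and $PSPACE$-complete word problem.
\end{cy}

Theorem 1.1 of \cite{O1} has a second assertion: the logarithm of the Dehn function $\Delta_G$ can also be made equivalent to $f$. For our simple group we obtain only the automatic half, $\log\Delta_G\preceq f$.

\medskip
The group $G$ is the group of units of an algebra $R$ over $\F$. The relations of $R$ simulate a machine, as in Murskii's embedding of semigroups \cite{Mu}, and this machine recognizes the word problem of $G$ itself. Several ingredients already occur in \cite{OA1}: algebras over $\F$, a program that refers to its own presentation, a self-embedding by long codes, selectors for basis words, and the use of Leavitt relations to kill a Steinberg kernel. That proof continues through a mapping torus and a twisted Brin--Thompson group. We avoid both by making $R$ itself simple and an infinite sum ring in the sense of Wagoner \cite{W}, and we use no results of \cite{OA1} or \cite{O1}. For the Leavitt algebra, the group of units is shown to be simple and finitely presented in \cite{KT,Kh}. Our matrix calculations are modelled on the classical ones for Steinberg groups (compare \cite{KM}); the main task is to carry all of them out with only a linear loss of space.

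Section \ref{mach} deals with machines and proves Theorem \ref{converse}. Section \ref{alg} constructs $R$. Section \ref{units} shows that $G$ is finitely generated and simple, and Section \ref{sw} gives the finite presentation together with the space bound.

\section{Machines}\label{mach}

The first two subsections supply the lower bound $S_G\succeq f$. The third turns a machine into rewriting rules that will become relations of $R$.

\subsection{Definitions}

As in \cite{O1}, a $DTM$ \emph{recognizes} the set of inputs it accepts. Its \emph{space complexity} at $n$ is the largest number of squares used on an accepted input of length $\le n$. This function is recursive iff the recognized language is decidable. We use two standard results.

\emph{Reingold's theorem} \cite{Re}. Given access to the adjacency matrix of an undirected graph with $V$ vertices, one can decide deterministically, with work space $O(\log V)$, whether two vertices are connected.

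\emph{The recursion theorem} \cite[Section 6.1]{Si}. For every algorithm $\cal A$ with two inputs there is a one-tape $DTM$ $T$ which, on input $v$, writes its own description and then runs ${\cal A}(T,v)$. This changes the space by at most a constant factor.

The first lemma is the usual diagonal argument.

\begin{lemma}\label{diag}
Let the space complexity $f$ of a $DTM$ $M$ be recursive. There is a decidable language $D\subset\{0,1\}^*$, recognized with space complexity $\preceq f$, such that every $DTM$ recognizing $D$ has space complexity $\succeq f$.
\end{lemma}

\begin{proof}
Encode pairs $(T,v)$, where $T$ is a $DTM$ and $v$ is an input of $M$, by binary words $[T,v]$ of length between $|v|$ and $c|v|+c_T$. Fix a universal machine which simulates each $T$ with a constant factor loss of space. Put $[T,v]$ in $D$ if $M$ accepts $v$, using $N(v)$ squares, and the simulation of $T$ on $[T,v]$ does not accept within space $N(v)$. Loops are detected by a counter, so $D$ is decidable and is recognized with space complexity $\preceq f$.

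Let $T$ recognize $D$ and let $M$ accept $v$. If the simulation accepted within space $N(v)$, then $T$ would accept a word outside $D$. Hence $[T,v]\in D$, and the simulation accepts using more than $N(v)$ squares. Now maximize over $|v|\le n$.
\end{proof}

\subsection{Deterministic search for a rewriting}

Let $\T$ be a finite rooted tree, growing downwards, with positive integer weights on its edges. A \emph{traversal} visits all vertices one at a time, each after its parent. After each visit, the edges joining visited and unvisited vertices are \emph{live}. The \emph{width} $\kappa(\T)$ is the minimum, over all traversals, of the largest total weight of the live edges. Subtrees are always connected, and passing to a subtree does not increase width. For an edge $x$, let $\T_x$ consist of $x$ and everything below it, and put $\kappa(x)=\kappa(\T_x)$.

Define the \emph{depth} $d(\T)$ to be $0$ for a single vertex. Otherwise remove a nonempty set of edges lying on one path, add their largest weight to the largest depth of a remaining component, and minimize over all choices.

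\begin{lemma}\label{trees}
We have $d(\T)\le24\kappa(\T)$.
\end{lemma}

\begin{proof}
Say that a tree has \emph{type} $(N,m,h)$ if its width is $\le N$ and $\kappa(x)\le N-h$ for every edge $x$ of weight $\le m$. Let $\T$ have an edge and have type $(N,m,2m)$. Then $m<N$. We claim that
\begin{equation}\label{round}
d(\T)\le 12m+\max d(\T'')
\end{equation}
for a family of subtrees $\T''$, each of type $(N,2m,4m)$ or of width $\le N-m$.

\emph{Step 1.} The edges with $\kappa>N-m$ lie on one path. Otherwise two of them, $x$ and $y$, are incomparable. In an optimal traversal of $\T$, take the first moment when the live weight in one of $\T_x,\T_y$, say in $\T_x$, exceeds $N-m$. The live edges outside $\T_x$ then weigh less than $m$ together, so each has $\kappa\le N-2m$. Hence none of them equals $y$ or lies above $y$, and both vertices of $y$ have been visited. Follow the given traversal of $\T_y$ up to this moment. Then finish the trees $\T_z$ one after another, optimally, for the live edges $z$ of $\T_y$. The live weight never exceeds $N-m$, contrary to $\kappa(y)>N-m$.

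Remove the edges with $\kappa>N-m$ and weight $\le4m$, if there are any. This costs at most $4m$, and every component $\T'$ has type $(N,4m,m)$.

\emph{Step 2.} Let $x_1,x_2,\dots$ be the topmost edges of weight $\le4m$ in $\T'$, and take an optimal traversal of $\T'$. If the live weight in each $\T'_{x_i}$ stays $\le N-4m$, then $\T'$ has type $(N,4m,4m)$. Otherwise take the first moment when this fails for some $i$. The live edges outside $\T'_{x_i}$ weigh less than $4m$ together. Remove them and $x_i$, one edge at a time, at a total cost of at most $8m$.

Every component lying below a removed edge has width $\le N-m$, by the type of $\T'$. The component of the root consists of visited vertices. By the choice of the moment, every $x_j$ that it retains has $\kappa(x_j)\le N-4m$ there, so this component has type $(N,4m,4m)$. This proves (\ref{round}).

We now show that width $\le N$ implies depth $\le24N$, by induction on $\lfloor2N\rfloor$. A tree of width $\le N$ has type $(N,\frac12,1)$. Apply (\ref{round}) with $m=\frac12,1,2,\dots$. Each resulting chain of subtrees reaches, at some $m<N$, a tree of width $\le N-m$, at a total cost less than $24m$. That tree has depth $\le24(N-m)$ by induction.
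\end{proof}

\begin{proof}[Proof of Theorem \ref{converse}]
A step of a rewriting involves one word (the discarded empty word), two words (an insertion, deletion or shift), or three words $uv,u,v$. In each case, if all these words but one vanish in $G$, then so does the last one.

For a finite set of words $\Hy$ and an integer $d\ge0$, declare $\Hy\vdash_d w$ if one of the following holds.
\begin{itemize}
\item[(i)] The word $w$ is one of the words of a step, and the others belong to $\Hy$.
\item[(ii)] For some $1\le m\le d$ we have $\Hy\cup\{z,z'\}\vdash_{d-m}w$, where $z$ and $z'$ are connected to the empty word in the following graph. The vertices are the words of length $\le m$, and $y,y'$ are adjacent if both $\Hy\cup\{y\}\vdash_{d-m}y'$ and $\Hy\cup\{y'\}\vdash_{d-m}y$.
\end{itemize}
This relation is monotone in $\Hy$ and $d$. By induction on $d$, if the words of $\Hy$ vanish and $\Hy\vdash_dw$, then $w$ vanishes. By Reingold's theorem, a level of the recursion with parameter $m$ stores $O(m)$ bits. The parameters of nested levels add up to at most $d$. So $\emptyset\vdash_dw$ is decidable in space $O(d+|w|)$. Our machine tests it for $d=0,1,2,\dots$.

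Suppose that $w$ has a rewriting of space $N$. We may assume that empty words are never split off and are discarded as soon as they appear. Form a tree $\T$ whose vertices are the steps. An edge labelled $u$, of weight $\max(1,|u|)$, joins the step producing a word $u$ to the step applied to that word. Then $\kappa(\T)\le N+1$. The \emph{ends} of a subtree are the edges with exactly one vertex in it. The root has one additional end, labelled $w$.

We claim that if $e$ is an end of a subtree $\T'$ and $\Hy$ contains the labels of its other ends, then $\Hy\vdash_{d(\T')}e$; here edges stand for their labels. For a single vertex this is (i). Otherwise let $z_1,\dots,z_k$ be the edges removed in the definition of $d(\T')$, in order along their path. Let $\T_0,\dots,\T_k$ be the components, so that $z_j$ joins $\T_{j-1}$ and $\T_j$, and let $e$ be an end of $\T_i$. By induction applied to the other components, the sequences $z_1,\dots,z_i$ and $z_k,\dots,z_{i+1}$, each preceded by the empty word, are paths in the graph of (ii). Induction applied to $\T_i$ now gives (ii) with $z=z_i$ and $z'=z_{i+1}$, where $z_0$ and $z_{k+1}$ are empty.

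By the claim and Lemma \ref{trees}, the machine accepts $w$ with $d\le24(N+1)$.
\end{proof}

\subsection{Machines as decreasing rules}

Words in an ordered alphabet are compared first by length and then lexicographically. Put $I=\{0,1,\square\}$. Let $T$ be a one-tape $DTM$ with inputs in $\{0,1\}^*$ and blank $\square$. We assume that its tape is infinite only to the right, that it starts on the last letter of the input, and that it moves at every step.

\begin{lemma}\label{shuttle}
From $T$ one can effectively construct a finite ordered alphabet $\Sigma_T$ and finitely many rules $l\to r$, with words $l>r$, having the following properties. The alphabet consists of \emph{left letters} (including $I$ and two markers $\lm,\lm_0$), \emph{right letters} (including a copy $I'$ of $I$ and a marker $\rmk$), and \emph{heads} (including $\rho$).
\begin{enumerate}
\item A left side consists of one head, possibly preceded by a left letter and possibly followed by a right letter. Occurrences of left sides in a word never share a letter. The rules with $\rho$ on the left are $\rho a'\to a\rho$ ($a\in I$) and one rule with left side $\rho\rmk$.
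\item For $u\in I^*$ let $Z(u)$ be the irreducible descendant of $\lm u\rho\rmk$. If $Z(u)$ is nonempty, then it has length $|u|+3$, begins with $\lm$ or $\lm_0$, ends with $\rmk$, and contains no other marker and no $\rho$. The word $u$ can be read from it letter by letter.
\item If $Z(u)$ is empty, then $u=\square^iv\square^j$ with $v$ accepted by $T$. If $T$ accepts a nonempty word $v$ in space $N\ge|v|$, then $Z(\square^iv\square^j)$ is empty for some $i,j=O(N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The remaining left letters are pairs $(a,\xi)$ with $a\in I$. Here $\xi$ is either a binary counter digit or a square of $T$, that is, a tape letter possibly carrying a state. Each left letter $b$ other than a marker has a right copy $b'$. A head has a direction and a finite memory. Order the letters so that
\[
\text{left-moving heads}<\text{left letters}<\text{right-moving heads},
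\]
$\lm_0<\lm$, and $(a,0)<(a,1)$ for counter digits. Then the following rules decrease words: a move to the right $ha'\to bh_1$, a move to the left $ah\to h_1b'$, a turn to the left $h\rmk\to h_1\rmk$, and a turn to the right $ah\to bh_1$ with $b<a$. We use such rules for the following deterministic program, which never changes the $I$-component of a letter.

The head $\rho$ moves right and turns at $\rmk$. The new head moves left and checks that $u=\square^iv\square^j$ with $v\in\{0,1\}^+$, stopping if this fails. On its way it writes the initial configuration of $T$ on $v\square^j$ and the digit $1$ on each letter of $\square^i$. It turns at $\lm$, replacing this marker by $\lm_0$.

After this the head sweeps back and forth. When it passes a state of $T$ whose next move is in the direction of the sweep, it performs this move and carries the new state to the next square. A state carried off the squares is lost. Going left, the head passes the digits $0$, changes the first digit $1$ to $0$, and turns. Going right, it sets the digits it passes to $1$. If it reaches $\lm_0$, it stops. Thus each round trip simulates at least one step of $T$, as long as $T$ is running, and lowers the counter by one.

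If a sweep to the right has met the accept state, then at $\rmk$ the head turns into a left-moving head $\omega$. Its rules are $a\omega\to\omega$, for left letters $a$ other than markers, and $\lm_0\omega\rmk\to1$.

Two left sides cannot share a head, by determinism. They cannot share another letter, since it would be both left and right. The other assertions follow from the program, since an accepting computation in space $N$ has $2^{O(N)}$ steps.
\end{proof}

\section{Algebras}\label{alg}

Until the final subsection we fix a nondecreasing function $f$, a group $H$ with a finite generating set $A$, and a language $D\subset\{0,1\}^*$. We assume that $D$ and the word problem of $H$ are decidable, and are recognized by $DTM$s with space complexity $\preceq f$. We first define an algebra for an arbitrary machine $T$ and then choose $T$. Everything needed later is collected in Lemma \ref{ring}.

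\subsection{Construction of the algebra}

Let $\Sigma$ be the disjoint union of four alphabets:
\[
A^{\pm1}\cup\{\delta_0,\delta_1,\delta_L,\delta_R\},\qquad \Sigma_T,\qquad \{p,p',q,q',c_0,c_1\},
\]
\[
\{s_0,s',s'',t_0,t_1,\mu,\mu_0,\mu_1\}.
\]
Order $\Sigma$ by extending a fixed order of the first alphabet, the order of $\Sigma_T$, and $s_0<s'<\mu<t_1$. Put $s_1=s's''$. For $v=v_1\dots v_k\in\{0,1\}^*$ put $\delta(v)=\delta_L\delta_{v_1}\dots\delta_{v_k}\delta_R$. For a nonempty word $\gamma$ in $c_0,c_1$ put $P_\gamma=p\gamma p'$ and $Q_\gamma=q'\gamma q$.

List the eight pairs $(t_kt_jt_i,\ s_is_js_k)$, where $i,j,k\in\{0,1\}$, as $(a_1,b_1),\dots,(a_8,b_8)$. Let $X$ be an alphabet with one letter $x$ for each polynomial
\[
\hat x=1+b_iya_j\in\F\langle\Sigma\rangle\qquad(i\ne j,\ y\in\Sigma\cup\{1\}).
\]
These have degree $\le10$. For a word $w$ over $X$, let $\hat w$ be the corresponding product.

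Choose $\ell\ge11$ with $2^\ell\ge|X|$, an injection $\phi\colon X\to\{0,1\}^\ell\subset I^*$, and an order-preserving injection $\psi\colon\Sigma\to\mu\{\mu_0,\mu_1\}^\ell$. Extend $\phi$ to words and $\psi$ to an endomorphism of $\F\langle\Sigma\rangle$. Then $\psi$ preserves the order of words, and two occurrences of codewords $\psi(y)$ coincide or are disjoint.

The words $\phi(x)$ and $\square$ are called \emph{blocks}. Put $\val(\phi(x))=\hat x$ and $\val(\square)=1$. Extend $\val$ multiplicatively to products of blocks, and by zero to the other words of $I^*$. Then $\val(\beta u)=\val(\beta)\val(u)$ for every block $\beta$ and every $u\in I^*$.

The algebra $R$ is the quotient of $\F\langle\Sigma\rangle$ by the following rules, regarded as relations. A word is \emph{irreducible} if it contains no left side of a rule.

\begin{itemize}
\item[(R1)] $u\to v$, if $u>v$ are words over $A^{\pm1}$ equal in $H$; and $\delta(v)\to0$, if $v\in D$.
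\end{itemize}
Fix a machine $M_0$ deciding the set (R1), and a machine $M_1$ recognizing it with space complexity $\preceq f$. Call $k$ \emph{ample} for $n$ if $k\ge|\Sigma|^{n+1}$ and $M_0$ uses space $\le k$ on all candidate rules with sides of length $\le n$. This holds for all large $k$ and can be tested in space $O(k+n)$. Let $\nu(m)$ be the position of $m$ in the ordered list of nonempty words over $\Sigma$.
\begin{itemize}
\item[(R2)] The rules of Lemma \ref{shuttle}; the rules $\lm\beta u\rho\to\val(\beta)\,\lm u\rho$ for blocks $\beta$ and $u\in I^*$; and $Z(u)\to\val(u)$ whenever $Z(u)$ is nonempty.
\item[(R3)] For $m\in\Sigma^*$ and $|\gamma|=|\gamma'|>|m|$:
\[
P_\gamma Q_\gamma\to1,\qquad P_\gamma mQ_{\gamma'}\to0\quad(\gamma\ne\gamma'),\qquad P_\gamma mQ_\gamma\to\epsilon\in\F.
\]
The last rule is included only if $m$ is nonempty and irreducible, $|\gamma|$ is ample for $|m|$, and the $\nu(m)$-th letter of $\gamma$ is $c_\epsilon$.
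\item[(R4)] For $i\in\{0,1\}$, $y\in\Sigma$ and $m\in\Sigma^*$:
\begin{gather*}
t_is_i\to1,\qquad t_is_{1-i}\to0,\qquad t_0\psi(y)\to yt_0,\qquad \psi(y)s_0\to s_0y,\\
t_1\psi(y)\to\psi(y)t_1,\qquad\psi(y)s_1\to s_1\psi(y),\qquad s_1\psi(m)t_1\to\psi(m)+s_0mt_0.
\end{gather*}
\item[(R5)] $\psi(l)\to\psi(r)$ for every rule $l\to r$, including the rules (R5).
\end{itemize}
This is a definition by induction on the length of the left side. Every monomial of a right side is smaller than the left side. An element $U(l-r)V$, where $l\to r$ is a rule and $U,V$ are words, is called a \emph{relation at} the word $UlV$.

\subsection{Choice of the machine}

\begin{lemma}\label{fixed}
One can choose $T$ so that the following hold for the algebra $R$ built from $T$.
\begin{enumerate}
\item Every input accepted by $T$ has the form $\phi(w)$, where $\hat w-1$ is a sum of relations at words of length $\le10|w|$.
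\item If the irreducible words are linearly independent in $R$, then $T$ accepts $\phi(w)$ for every nonempty $w$ with $\hat w=1$ in $R$, in space $\preceq f(|w|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We describe an algorithm ${\cal A}(T,v)$, making the choices of the previous subsection in some effective way. Constants may depend on $T$.

Call a rule \emph{external} if it is the image of a rule (R1) under some $\psi^k$, $k\ge0$. The other rules are recognized from their left sides in linear space. Indeed, after decoding $\psi$ as often as possible, only the last kind of rule (R3) needs a comment. There we first check that $|\gamma|$ is ample for $|m|$. We then test the subwords of $m$ recursively, using $M_0$ for external rules. The recursion has depth $\le|m|$ and stores $O(|m|)$ symbols at each level. So it needs space $O(|m|^2+|\gamma|)=O(|\gamma|)$.

Every nonzero right side is a product of words and of $j\ge0$ sums of two words, and its $2^j$ monomials are at least $j$ letters shorter than the left side. Here we use $\ell\ge11$ and $|s_1|=2$.

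The algorithm rejects unless $v=\phi(w)$. For $N\ge|v|$, call a rule \emph{available} if it is not external or if $M_1$ accepts the underlying rule (R1) within space $N$. Expand $\hat w$. In each monomial apply the first applicable available rule, in a fixed order of search, expand, and continue as long as possible. Let $\red_N(w)$ be the sum of the terminal monomials.

By the previous paragraph, a branch of this process is specified by at most $11|w|$ binary choices. It can be followed in space $O(N)$. Running through all branches, we compute any coefficient of $\red_N(w)$ in space $O(N)$. The algorithm tries $N=|v|,|v|+1,\dots$ and accepts as soon as $\red_N(w)=1$.

Take $T$ from the recursion theorem. Assertion 1 holds by construction. For some $N\preceq f(|w|)$, all rules with left sides of length $\le10|w|$ are available. Then $\red_N(w)$ is a sum of irreducible words equal to $\hat w$ in $R$, which gives assertion 2.
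\end{proof}

We fix this machine $T$ from now on.

\subsection{Normal forms}

\begin{lemma}\label{basis}
The irreducible words form a basis of $R$.
\end{lemma}

\begin{proof}
An \emph{ambiguity} is a word $W$ covered by two occurrences of left sides which share a letter. By Bergman's diamond lemma \cite[Theorem 1.2]{Be}, it suffices to show that the results of applying the two rules are congruent modulo relations at words smaller than $W$. We use induction on $|W|$.

\emph{Ambiguities involving (R3).} Let $W_1=P_\gamma mQ_{\gamma'}$ be a left side. A left side from another family contains no letters of the third alphabet, so if it meets $W_1$, it lies inside $m$. Suppose that a left side $W_2=P_\eta\bar mQ_{\eta'}$ begins at a letter of $W_1$. If they begin together, then $\gamma=\eta$. Neither $m$ nor $\bar m$ is long enough to contain the final factor $Q$ of the other word, so the two rules coincide. Otherwise $P_\eta$ lies in $m$, and $|\bar m|<|\eta'|<|\gamma'|$. Then the last letter of $W_1$ can neither end $W_2$ nor lie in $\bar m$, so $W_2$ lies inside $m$.

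Thus, in an ambiguity, $m$ is reducible. Hence $\gamma\ne\gamma'$. Rewriting $m$ does not increase its length, so both results reduce to $0$.

The left sides of (R1), of (R2), and of (R4)--(R5) use three disjoint alphabets, so these cases can be treated separately.

\emph{Rules (R1).} The words $\delta(v)$ give no ambiguities. In the other ambiguities both results are words smaller than $W$ and equal in $H$. They coincide or form a rule.

\emph{Rules (R2).} In a left side, a left marker can only be the first letter and $\rmk$ can only be the last. So a left side meeting $Z(u)$ lies inside it. By Lemma \ref{shuttle}(2) and the definition of $Z(u)$, the rules $Z(u)\to\val(u)$ therefore give no ambiguities. By Lemma \ref{shuttle}(1), the only ambiguities are $\lm\beta u\rho a'$ and $\lm\beta u\rho\rmk$.

In the first, both results reduce to $\val(\beta)\lm ua\rho$. In the second they reduce to $\val(\beta)Z(u)$ and $Z(\beta u)$. For every $u\in I^*$, the difference $Z(u)-\val(u)$ is either a relation at $Z(u)$ or, when $Z(u)$ is empty, a sum of relations at words of length $\le|u|$. The latter follows from Lemmas \ref{shuttle}(3) and \ref{fixed}(1). So both results are congruent to $\val(\beta u)$ modulo relations at words smaller than $W$.

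\emph{Rules (R4) and (R5).} An ambiguity of two rules (R5) is the $\psi$-image of a shorter ambiguity. It is resolved by induction, because $\psi$ preserves the order. The other ambiguities are listed below, each with a polynomial to which both results reduce. Here $l\to r$ is any rule.
\[
\begin{array}{l|l}
W&\text{common result}\\ \hline
t_0\psi(y)s_0,\quad t_1\psi(y)s_1,\quad t_i\psi(y)s_{1-i}& y,\quad\psi(y),\quad0\\
t_0s_1\psi(m)t_1,\quad s_1\psi(m)t_1s_0&0,\quad0\\
t_1s_1\psi(m)t_1,\quad s_1\psi(m)t_1s_1&\psi(m)t_1,\quad s_1\psi(m)\\
\psi(y)s_1\psi(m)t_1&\psi(ym)+s_0ymt_0\\
s_1\psi(m)t_1\psi(y)&\psi(my)+s_0myt_0\\
t_0\psi(l),\quad t_1\psi(l)&rt_0,\quad\psi(r)t_1\\
\psi(l)s_0,\quad\psi(l)s_1&s_0r,\quad s_1\psi(r)\\
s_1\psi(mlm')t_1&\psi(mrm')+s_0mrm't_0
\end{array}
\]
This exhausts the ambiguities.
\end{proof}

Let $\deg r$ be the degree of the normal form of $r\in R$, with $\deg0=0$. It is the least degree of a polynomial representing $r$. From now on a letter $x\in X$ also denotes the value of $\hat x$ in $R$.

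\begin{lemma}\label{ring}
The algebra $R$ is nonzero and has the following properties.
\begin{enumerate}
\item $H$ embeds in $R^\times$, and $\deg h$ is the length of $h\in H$ with respect to $A$. Also $\delta(v)=0$ iff $v\in D$.
\item We have $t_is_i=1$, $t_is_{1-i}=0$ and $s_0t_0+s_1t_1=1$. The map $\psi$ is a unital endomorphism of $R$, and $\psi(r)=s_0rt_0+s_1\psi(r)t_1$.
\item For every $n$ there are words $P_i,Q_i$ ($i=1,2,3$) of length $n+4$ such that $P_iQ_i=1$, and $P_irQ_j=0$ whenever $i\ne j$ and $\deg r\le n$.
\item If $r\ne0,1$, then $ab=1$ and $arb=0$ for some $a,b\in R$. The algebra $R$ is simple.
\item There is a finite set of equalities between words over $Y=X\cup\Sigma_T$, valid in $R$, by which every word $w$ over $X$ equal to $1$ in $R$ can be transformed to the empty word through words of length $\preceq f(|w|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The empty word, the least words representing the elements of $H$, and the words $\delta(v)$ with $v\notin D$ are irreducible. This gives 1. Assertion 2 follows from (R4) and (R5). For 3, take three distinct words $\gamma$ of length $n+2$ in (R3).

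For 4, let $\epsilon+m_1+\dots+m_k$ be the normal form of $r$, where $\epsilon\in\F$, $k\ge1$ and the $m_i$ are nonempty. Take $\gamma$ of length ample for all $|m_i|$, with $c_\epsilon$ in position $\nu(m_1)$ and $c_0$ elsewhere. Then $P_\gamma Q_\gamma=1$ and $P_\gamma rQ_\gamma=\epsilon+\epsilon=0$. Applying this to $r+1$ gives $a,b$ with $arb=1$, so $R$ is simple.

For 5, take the rules of Lemma \ref{shuttle} and the equalities
\[
\lm\rho\rmk=1,\qquad \lm\rho=\lm\rho\,\square',\qquad x\,\lm\rho=\lm\rho\,\phi(x)'\quad(x\in X),
\]
which follow from (R2). They give
\[
w\to w\,\lm\rho\,\square'^{\,j}\rmk\to\lm\rho\,\square'^{\,i}\phi(w)'\square'^{\,j}\rmk\to\lm\square^i\phi(w)\square^j\rho\rmk\to1,
\]
where $i,j\preceq f(|w|)$ are provided by Lemmas \ref{basis}, \ref{fixed}(2) and \ref{shuttle}(3).
\end{proof}

\section{The group of units}\label{units}

Put $G=R^\times$. We show that $G$ is generated by $X$, that ring operations change word length at most linearly, and that $G$ is simple. Recall that $R$ has characteristic $2$.

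\subsection{Slots}

A \emph{slot} is a pair $v=(a_v,b_v)$ of elements of $R$ with $a_vb_v=1$. Put $\pi_v=b_va_v$. The group $G$ acts on slots by $gv=(a_vg^{-1},gb_v)$. Each slot gives an embedding
\[
\iota_v\colon G\to G,\qquad\iota_v(h)=1+b_v(h+1)a_v,
\]
and $g\iota_v(h)g^{-1}=\iota_{gv}(h)$. Slots $u,v$ are \emph{orthogonal} if $a_ub_v=a_vb_u=0$. Then $\iota_u(G)$ and $\iota_v(G)$ commute, and we put
\[
e_{uv}(r)=1+b_ura_v,\qquad e_{uv}=e_{uv}(1),\qquad\tau_{uv}=e_{uv}e_{vu}e_{uv}.
\]
The involution $\tau_{uv}=\tau_{vu}$ interchanges $u$ and $v$. A slot $v$ has two orthogonal halves $v^i=(t_ia_v,b_vs_i)$, $i=0,1$, and Lemma \ref{ring}(2) gives
\begin{equation}\label{swindle}
\iota_v(\psi(h))=\iota_{v^0}(h)\,\iota_{v^1}(\psi(h)).
\end{equation}

The pairs $(a_i,b_i)$ are pairwise orthogonal slots, denoted simply by $1,\dots,8$, and $\sum\pi_i=1$. They identify $R$ with the ring of $8\times8$ matrices over $R$. The \emph{elementary matrices} $e_{ij}(r)$ satisfy
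\begin{equation}\label{elem}
e_{ij}(r+r')=e_{ij}(r)e_{ij}(r'),\qquad e_{ij}(rr')=[e_{ik}(r),e_{kj}(r')]
\end{equation}
for distinct $i,j,k$. So they all lie in the group generated by the involutions of $X$. Every element of $R$ is a sum of units, since $b_ira_j=e_{ij}(r)+1$ and $b_ira_i=b_ira_j\tau_{ij}$.

For $J\subset\{1,\dots,8\}$ put $\pi_J=\sum_{j\in J}\pi_j$ and $G_J=\{g\in G:g+1\in\pi_JR\pi_J\}$. The \emph{support} of $g$ is the least $J$ with $g\in G_J$. Two orthogonal slots $u,v$ combine into the slot $(s_0a_u+s_1a_v,\ b_ut_0+b_vt_1)$ with idempotent $\pi_u+\pi_v$. So for each nonempty $J$ we can fix a slot, also denoted by $J$, with idempotent $\pi_J$. Then $G_J=\iota_J(G)$. Let $K=\{1,\dots,8\}\setminus\{2\}$. The stabilizer of the slot $2$ is $G_K$.

We will represent products in $R$ by products of units, using a version of the usual dilation of an operator. For $y\in R$ and distinct $i,j\in\{2,3,4,5\}$, let $\Lambda_y^{ij}$ be the matrix which changes three coordinates of a column $\xi\in R^8$ simultaneously:
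\begin{equation}\label{dil}
\xi_1\mapsto y\xi_1+t_0\xi_j,\qquad\xi_i\mapsto s_0\xi_1+s_1\xi_i,\qquad\xi_j\mapsto t_1\xi_j.
\end{equation}
It is invertible, because $(\xi,\eta)\mapsto s_0\xi+s_1\eta$ is a bijection $R^2\to R$ with inverse $(t_0,t_1)$. For a word $m=y_1\dots y_k$ put $\Lambda_m^{ij}=\Lambda_{y_1}^{ij}\cdots\Lambda_{y_k}^{ij}$. On columns with $\xi_j=0$, this matrix keeps $\xi_j=0$ and multiplies $\xi_1$ by $m$. In particular $a_1\Lambda_m^{ij}b_1=m$.

\subsection{Generators and lengths}

\begin{lemma}\label{factor}
There is a constant $C$ such that every $g\in G$ is a product of at most $C$ elementary matrices $e_{ij}(r)$ with the following property. Each $r$ is obtained from $g^{\pm1}$ and words over $\Sigma$ of length $\le C(1+\deg g+\deg g^{-1})$ by at most $C$ additions, multiplications and applications of $\psi$. In particular, $X$ generates $G$.
\end{lemma}

\begin{proof}
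If a slot $v$ is orthogonal to $2$, then $e_{v2}=\prod_{j\ne2}e_{j2}(a_jb_v)$ and $e_{2v}=\prod_{j\ne2}e_{2j}(a_vb_j)$. This gives an explicit factorization of $\tau_{2v}$.

Take $P_i,Q_i$ from Lemma \ref{ring}(3) with $n=\deg g+\deg g^{-1}+6$. The slot $u=(P_1a_1,b_1Q_1)$ is orthogonal to $2$, to $v=(P_2,Q_2)$, and to $gv$. Put $\theta=\tau_{2u}$. Then $\theta$, $\tau_{uv}=\theta\tau_{2,\theta v}\theta$ and $\tau_{u,gv}=\theta\tau_{2,\theta gv}\theta$ have explicit factorizations. The element
\[
g'=\theta\,\tau_{u,gv}\,g\,\tau_{uv}\,\theta
\]
fixes the slot $2$. So $g'=\iota_K(h)$, where $h^{\pm1}=a_Kg'^{\pm1}b_K$. Conjugating by $\tau_{2K}$ and then by $\tau_{2,1^0}$, we are left with $\iota_{1^0}(h)$.

Put $k=\psi(h)$. For $z=1$ and for $z=1^1$, Whitehead's identity
\[
\iota_z(k)\iota_2(k^{-1})=e_{z2}(k)\,e_{2z}(k^{-1})\,e_{z2}(k)\,\tau_{z2}
\]
expresses the left side through six elementary matrices. By (\ref{swindle}), the quotient of these two elements is $\iota_{1^0}(h)$.
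\end{proof}

Let $|g|$ be the length of $g\in G$ with respect to $X$, and put $\|r\|=|e_{12}(r)|+1$ for $r\in R$. Permutation matrices normalize $X$, so any other pair of indices gives the same number.

\begin{lemma}\label{length}
There is a constant $C$ such that for all $r,r'\in R$, $g\in G$ and $m\in\Sigma^*$:
\begin{enumerate}
\item $\|r+r'\|$ and $\|rr'\|$ are at most $2\|r\|+2\|r'\|$;
\item $\|g\|\le C(|g|+1)$ and $\|\psi(r)\|\le C\|r\|$;
\item $\|m\|\le C(|m|+1)$, and a word for $e_{12}(m)$ is computable in linear time;
\item $|g|\le C(\|g\|+\|g^{-1}\|)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assertion 1 follows from (\ref{elem}). The endomorphisms $\iota_1$ and $\psi$ of the finitely generated group $G$ are Lipschitz. So 2 follows from
\[
e_{12}(g)=\iota_1(g)e_{12}\iota_1(g)^{-1},\qquad\psi(r)=\psi(a_1)\psi(e_{12}(r))\psi(b_2).
\]
The same formulas and $m=a_1\Lambda_m^{23}b_1$ give 3. Finally, $r=a_1e_{12}(r)b_2$ shows that $\deg r\le10\|r\|$, so 4 follows from 1--3 and Lemma \ref{factor}.
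\end{proof}

\subsection{Simplicity}

\begin{lemma}\label{simple}
The group $G$ is simple.
\end{lemma}

\begin{proof}
Let $g\ne1$ lie in a normal subgroup $\cal N$. By Lemma \ref{ring}(4) choose $a,b$ with $ab=1$ and $agb=0$. Take $P_i,Q_i$ from Lemma \ref{ring}(3) for a large $n$, and put $\xi=bQ_1P_2$. Then $\xi^2=0$, and $\cal N$ contains the commutator
\[
h=(1+g\xi g^{-1})(1+\xi).
\]
We have $h\ne1$, since $P_1a\cdot g\xi g^{-1}=0$ while $P_1a\cdot\xi=P_2\ne0$.

The element $h$ fixes the slot $(P_3a_1,b_1Q_3)$, which is orthogonal to $2$. So $h$ is conjugate into $G_K$, and hence to $\iota_2(k)$ for some $k\ne1$. Therefore $\cal N$ contains $[\iota_2(k),e_{21}]=e_{21}(k+1)$. By (\ref{elem}) and conjugation by permutation matrices, the set $\{r:e_{21}(r)\in{\cal N}\}$ is an ideal of $R$. It is nonzero, so it equals $R$, and $\cal N$ contains $X$.
\end{proof}

\section{Spaces of words}\label{sw}

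We first contract the vanishing words that lie in a subgroup $G_J$ with $J$ proper. This uses the machine. We then reduce an arbitrary vanishing word to these.

Let ${\cal X}\supset X$ be a finite symmetric subset of $G$, and let $\cal R$ consist of all words over $\cal X$ of length $\le L$ that vanish in $G$. The proofs below use only finitely many letters and relations, independent of the word being contracted. We take $\cal X$ and $L$ large enough to include them. We do not assume that $\langle{\cal X}\mid{\cal R}\rangle$ presents $G$; this will follow.

Write $U\approx V$ if $U$ can be transformed to $V$, using $\cal R$, through words of length $O(|U|+|V|+1)$. Given a parameter $n$, write $U\simeq V$ if this can be done through words of length $\le cf(cn)+cn$. The constants are always independent of the words and of $n$. The space of a succession of transformations is the maximum of their spaces, so the number of transformations does not matter. For a word $g$ whose letters are units and a fixed slot $v$, let $g_v$ be the word obtained by applying $\iota_v$ to each letter.

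\subsection{Words with proper support}

Noninvertible letters are expensive to imitate in a group, so we first bound their number in Lemma \ref{ring}(5).

\begin{lemma}\label{four}
There are a finite alphabet $Y_1\supset X$ of elements of $R$ and a finite set of equalities between words over $Y_1$, valid in $R$, with the following property. Every word $w$ over $X$ equal to $1$ can be transformed to the empty word through words of length $\preceq f(|w|)$, each having at most four noninvertible letters.
\end{lemma}

\begin{proof}
All indices $i,j,k,k'$ below are distinct members of $\{2,3,4,5\}$. Let $B_{jk}$ be the matrix
\[
\xi_j\mapsto t_1\xi_j,\qquad\xi_k\mapsto s_0t_0\xi_j+s_1\xi_k.
\]
Its inverse is $B_{kj}$. From (\ref{dil}) we obtain
\begin{equation}\label{switch}
\Lambda_y^{ij}=\Lambda_y^{ik}B_{jk},\qquad\Lambda_y^{ij}=B_{ki}\Lambda_y^{kj}.
\end{equation}
Let $Y_1$ consist of $X$, all $\Lambda_y^{ij}$ with $y\in Y$, all $B_{jk}$, and the four noninvertible elements $a_1$, $b_1$, $\epsilon_2=1+\pi_2$, $\epsilon_3=1+\pi_3$. Take all valid equalities of a sufficiently large bounded length.

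We claim that for $m\in Y^*$ the word $\Lambda_m^{ij}b_1$ can be transformed to $\Lambda_m^{ik}b_1$ through words of length $\le|m|+2$ whose only noninvertible letter is $b_1$. The induction is that of the Tower of Hanoi. For $m=ym'$,
\[
\Lambda_y^{ij}\Lambda_{m'}^{ij}b_1\to\Lambda_y^{ij}\Lambda_{m'}^{ik'}b_1\to\Lambda_y^{ik}B_{jk}\Lambda_{m'}^{ik'}b_1\to\Lambda_y^{ik}\Lambda_{m'}^{ik'}b_1\to\Lambda_y^{ik}\Lambda_{m'}^{ik}b_1.
\]
The first and last arrows use the inductive hypothesis. In the third, $B_{jk}$ commutes with the letters to its right and is absorbed by $b_1$. The second equality in (\ref{switch}) gives the mirror statement for $a_1\Lambda_m^{ij}$ and $a_1\Lambda_m^{kj}$.

Write $\Lambda_m=\Lambda_m^{23}$. The letter $\epsilon_3$ commutes with every $\Lambda_y^{24}$, and $\epsilon_3b_1=b_1$. Hence we have transformations
\[
\Lambda_mb_1\to\Lambda_m^{24}b_1\to\epsilon_3\Lambda_m^{24}b_1\to\epsilon_3\Lambda_mb_1,
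\]
and likewise $a_1\Lambda_m\to a_1\Lambda_m\epsilon_2$. Using the first of these and $xa_1=a_1\Lambda_x\epsilon_3$, we transform $xa_1\Lambda_mb_1$ to $a_1\Lambda_{xm}b_1$. So $w$ can be transformed to $wa_1b_1$ and then to $a_1\Lambda_wb_1$.

Now follow the derivation of Lemma \ref{ring}(5), representing each word $m$ by $a_1\Lambda_mb_1$. To replace $m_1lm_2$ by $m_1l'm_2$, pass to
\[
a_1\Lambda_{m_1}\cdot\epsilon_2\Lambda_l\epsilon_3\cdot\Lambda_{m_2}b_1.
\]
The middle factor equals $\operatorname{diag}(l,0,0,1,1,1,1,1)$, so it can be replaced by $\epsilon_2\Lambda_{l'}\epsilon_3$. Then remove $\epsilon_2$ and $\epsilon_3$. The derivation ends with $a_1b_1=1$.
\end{proof}

\begin{lemma}\label{corner}
Let $J$ be a nonempty proper subset of $\{1,\dots,8\}$. If a word $w$ over $X$ of length $\le n$ vanishes in $G$, then $w_J\simeq1$.
\end{lemma}

\begin{proof}
Fix three pairwise orthogonal slots $u,v,z$; only finitely many triples will be needed. Write each noninvertible letter of $Y_1$ as a sum of units. Let $\cal U$ be a finite symmetric set containing these units and the invertible letters of $Y_1$.

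For a word $g$ over $\cal U$, the word $E(g)=g_ue_{uv}g_u^{-1}$ represents $e_{uv}(g)$. We have
\begin{equation}\label{sides}
g_ue_{uv}g_u^{-1}\approx g_v^{-1}e_{uv}g_v.
\end{equation}
Indeed, apply this relation to the innermost letter, move the two new letters to the outside by commutation, and repeat. The same holds for the other pairs of our slots. Since $e_{uv}=[e_{uz},e_{zv}]$, it follows that
\[
E(h)\approx[h_ue_{uz}h_u^{-1},e_{zv}]\approx[h_z^{-1}e_{uz}h_z,e_{zv}].
\]
Every letter of the last word commutes with $e_{uv}$. Applying this to $g^{-1}h$ and conjugating by $g_u$, we get $E(g)E(h)\approx E(h)E(g)$.

A word $W$ over $Y_1$ with at most four noninvertible letters expands into a sum of boundedly many words $g$ over $\cal U$, each of length $|W|$. Let $E(W)$ be the product of the words $E(g)$. It has length $O(|W|+1)$, and the order of its factors is immaterial up to $\approx$. By (\ref{sides}),
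\[
E(W_1lW_2)\approx\prod_{g,h}g_uh_v^{-1}\,E(l)\,h_vg_u^{-1},
\]
where $g$ and $h$ run over the summands of $W_1$ and $W_2$. If $l=l'$ is one of the equalities used in Lemma \ref{four}, then $E(l)=E(l')$ is a fixed relation of $G$. Therefore $E(W_1lW_2)\approx E(W_1l'W_2)$, and Lemma \ref{four} gives
\[
w_ue_{uv}w_u^{-1}\simeq e_{uv}.
\]
Interchanging $u$ and $v$ and using (\ref{sides}), we also obtain $w_u^{-1}e_{vu}w_u\simeq e_{vu}$. Consequently
\begin{equation}\label{move}
w_u\simeq\tau_{uv}w_u\tau_{uv}\approx w_v.
\end{equation}

It remains to apply the Eilenberg swindle. Obtain $w'$ from $w$ by replacing each letter $x$ with a fixed word over $X$ for $\psi(x)$. Then $w'$ vanishes and has length $O(n)$. Apply (\ref{move}) to $w'$ and the triples $(1,2,3)$ and $(1^1,2,3)$. This gives $w'_1\simeq w'_2\simeq w'_{1^1}$. On the other hand, $w'_1\approx w_{1^0}w'_{1^1}$ by (\ref{swindle}), applied to each letter of $w$, and by commutation. Hence $w_{1^0}\simeq1$.

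Finally, choose $j\notin J$. The slot $1^0$ can be moved to $2$, then to $j$, then to $J$ by fixed involutions $\tau$. Conjugating letter by letter gives $w_J\simeq1$.
\end{proof}

\subsection{Arbitrary words}

\begin{lemma}\label{final}
If a word $w$ over $\cal X$ of length $\le n$ vanishes in $G$, then $w\simeq1$. Thus $G=\langle{\cal X}\mid{\cal R}\rangle$ and $FL_G\preceq f$.
\end{lemma}

\begin{proof}
Call $g\in G$ \emph{small} if $|g|=O(n)$. By Lemma \ref{length}, a unit is small if it and its inverse are obtained by boundedly many ring operations from small units and words over $\Sigma$ of length $O(n)$. All units below are small for this reason, with uniform constants.

If $g\ne1$ has proper support $J$, put $[g]=W_J$, where $W$ is a shortest word over $X$ for $a_Jgb_J$. Let $[1]$ be empty. If $g$ is small, then so is $a_Jgb_J$, and $[g]$ has length $O(n)$. For $J'\subset J$, each letter $\iota_{J'}(x)$ equals a fixed word in the letters $\iota_J(X)$. So Lemma \ref{corner} yields the following rule.
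\begin{itemize}
\item[$(*)$] If boundedly many small elements $h_1,\dots,h_k$ lie in one $G_J$ with $J$ proper, and $h_1\cdots h_k=1$, then $[h_1]\cdots[h_k]\simeq1$.
\end{itemize}

The group $G$ is generated by $\tau_{12}$ and the elements of $X$ whose support omits $1$. These generators are involutions with supports of size at most two. After multiplying $n$ by a constant, we may assume that $w=[x_n]\cdots[x_1]$ for such generators $x_k$. Put $g_k=x_k\cdots x_1$, so that $g_0=g_n=1$. By Lemma \ref{ring}(3) there are words $P_i,Q_i$ of length $O(n)$ for which the slots
\[
u=(P_1a_1,b_1Q_1),\qquad u'=\tau_{12}u=(P_1a_2,b_2Q_1)
\]
are orthogonal to all the slots $v_k=g_k(P_2,Q_2)$. They are also orthogonal to each other. Each $x_k\ne\tau_{12}$ fixes $u$.

For $v=v_k$ and $p\in\{u,u'\}$ define the words
\[
\be_{vp}=\prod_{j=1}^8[1+\pi_jb_va_p],\qquad\be_{pv}=\prod_{j=1}^8[1+b_pa_v\pi_j].
\]
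Put also $\be_{uu'}=[e_{uu'}]$ and $\be_{u'u}=[e_{u'u}]$. For distinct $p,q\in\{u,u',v\}$ the word $\be_{pq}$ represents $e_{pq}$, and we put $\bt_{pq}=\be_{pq}\be_{qp}\be_{pq}$. Every factor has support in a set $\{1,2,j\}$. Note that $a_p\pi_jb_v=a_v\pi_jb_p=0$ for $p\in\{u,u'\}$. So if $1+\xi$ is a factor of $\be_{pq}$ and $1+\eta$ is a factor of $\be_{p'q'}$, then
\begin{equation}\label{zero}
\xi\eta=0\quad\text{unless}\quad q=p'.
\end{equation}

\emph{Step 1.} For $\{p,q,r\}=\{u,u',v\}$ the Steinberg relations hold:
\[
\be_{pq}^2\simeq1,\qquad[\be_{pq},\be_{pr}]\simeq[\be_{qp},\be_{rp}]\simeq1,\qquad[\be_{pq},\be_{qr}]\simeq\be_{pr}.
\]
In the first three, the factors involved have square $1$ and commute by (\ref{zero}), and $(*)$ applies to each pair. In the last, factors $1+\xi$ of $\be_{pq}$ and $1+\eta$ of $\be_{qr}$ have commutator $1+\xi\eta$. By (\ref{zero}), these commutators commute with each other and with the factors of both words. Each such identity involves at most six indices. So by $(*)$ the left side is $\simeq\prod[1+\xi\eta]$. If $q\ne v$, these are exactly the factors of $\be_{pr}$. If $q=v$, they lie in $G_{\{1,2\}}$ and have product $e_{pr}$, so $(*)$ applies again.

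These relations give $\bt_{pq}^2\simeq1$. They also show that conjugation by $\bt_{u'v}$ takes $\be_{uv}$ to $\be_{uu'}$ and $\be_{vu}$ to $\be_{u'u}$. Hence
\begin{equation}\label{braid}
\bt_{uv}\bt_{u'v}\simeq\bt_{u'v}\bt_{uu'}.
\end{equation}

\emph{Step 2.} For $x=x_k$ and $v=v_{k-1}$ we have
\begin{equation}\label{conj}
[x]\,\bt_{uv}\simeq\bt_{xu,xv}\,[x].
\end{equation}
Indeed, let $J$ be the support of $x$. Using $(*)$, merge the factors of $\be_{vu}$ with $j\in J$ into $[1+\pi_Jb_va_u]$. The element $x$ commutes with $\pi=\pi_J$ and with $\pi=\pi_j$ for $j\notin J$. So
\[
x(1+\pi b_va_u)x^{-1}=1+\pi b_{xv}a_{xu}
\]
for each of these $\pi$, and this identity involves at most five indices. By $(*)$ we get $[x]\be_{vu}\simeq\be_{xv,xu}[x]$. The word $\be_{uv}$ is treated in the same way.

\emph{Step 3.} Put $\bt_k=\bt_{uv_k}$. By (\ref{conj}), (\ref{braid}) and $(*)$,
\[
\bt_k[x_k]\bt_{k-1}\simeq
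\begin{cases}
[x_k]&\text{if }x_k\ne\tau_{12},\\
\bt_{u'v_k}[\tau_{uu'}\tau_{12}]&\text{if }x_k=\tau_{12}.
\end{cases}
\]
In both cases the right side is a product of at most $25$ words $[h]$, where $h$ fixes $u$ and has support of size at most three. Put $\theta=\tau_{2u}\in G_{\{1,2\}}$. For each such $h$, rule $(*)$ gives $[\theta][h][\theta]\simeq[\theta h\theta]$, and $\theta h\theta$ lies in $G_K$.

The elements $h_k=\theta\tau_{uv_k}g_k\tau_{uv_0}\theta$ also lie in $G_K$, and they are small with a constant independent of $k$. So $(*)$, applied in $G_K$, gives
\[
[x_k]\cdot\bt_{k-1}[\theta][h_{k-1}]\simeq\bt_k[\theta][h_k].
\]
Put $V_k=\bt_k[\theta][h_k][\theta]\bt_0$. We have shown that $[x_k]V_{k-1}\simeq V_k$. The words $[x_n]\cdots[x_{k+1}]V_k$ all have length $O(n)$, and therefore $wV_0\simeq V_n$. Finally, $v_n=v_0$ and $h_n=h_0=1$, so $V_n=V_0\simeq1$.
\end{proof}

\subsection{Proofs of main statements}

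\begin{proof}[Proof of Theorem \ref{main}]
Clearly (c) implies (b). Theorem \ref{converse} shows that (b) implies (a), since the generators of $H$ can be replaced by fixed words of the larger group.

Assume (a). The word problem of $H$ is decidable, because $f$ is recursive. Take $D$ from Lemma \ref{diag} and construct $R$ and $G=R^\times$. By Lemmas \ref{simple} and \ref{final}, the group $G$ is simple and finitely presented, with $FL_G\preceq f$. By Lemma \ref{ring}(1) it contains $H$. The length of $h\in H$ with respect to $A$ equals $\deg h\le10|h|$, so $H$ is undistorted.

By Lemma \ref{ring}(1), we have $v\in D$ iff $e_{12}(\delta(v))=1$. Lemma \ref{length}(3) produces a word for this element in linear time. So by Theorem \ref{converse} the language $D$ is recognized with space complexity $\preceq S_G$. Lemma \ref{diag} now gives $f\preceq S_G\le FL_G\preceq f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{linear}]
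For every integer $k\ge1$ there is a $DTM$ whose space complexity is recursive and equivalent to $n^k$. Apply Theorem \ref{main} to these functions.
\end{proof}

\begin{proof}[Proof of Corollary \ref{realiz}]
For (1), let $f$ be the space complexity of the machine given by Theorem \ref{converse} for $\Gamma$, and apply Theorem \ref{main}.

For (2), the third class lies in the first by Theorem \ref{main} with $H$ trivial. The first lies in the second, because finitely presented simple groups have decidable word problem. Now let $\Gamma$ be finitely presented. Consider the machine which, for $N=|w|,|w|+1,\dots$, marks $N$ squares and tests by Reingold's algorithm whether $w$ is connected to the empty word through words of length $\le N$. Its space complexity is equivalent to $FL_\Gamma$, and it is recursive if $FL_\Gamma$ is. So the second class lies in the third.
\end{proof}

\begin{proof}[Proof of Corollary \ref{complete}]
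Apply Sections \ref{alg}--\ref{sw} with $H$ trivial, $f(n)=n$, and $D$ the language of true quantified Boolean formulas. This language is $PSPACE$-complete and decidable in linear space \cite[Section 8.3]{Si}. The resulting simple group has linear filling length, so its word problem is in $PSPACE$. As above, $D$ reduces to this word problem in linear time.
\end{proof}

\end{document}
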